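# A short proof that 1-quasiconformal maps of sub-Riemannian manifolds are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Capogna, Citti, Le Donne and Ottazzi proved that 1-quasiconformal maps between sub-Riemannian contact manifolds are smooth. Their proof rests on $C^{1,\alpha}$ estimates for the degenerate subelliptic $Q$-Laplacian. We give a short proof that avoids these estimates and quotes no regularity theorem for nonlinear equations. It works on all equiregular sub-Riemannian manifolds, so it also proves the conjecture made by those authors.

## 1. Introduction

A sub-Riemannian manifold is a connected smooth manifold with a bracket-generating subbundle $H$ of the tangent bundle and a smooth metric on $H$. We write $d$ for its Carnot–Carathéodory distance. It is *equiregular* if, for every $j$, the brackets of length at most $j$ span a subbundle $H^{(j)}$.

A homeomorphism $f:M\to N$ is *quasiconformal* if
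$$H_f(p)=\limsup_{\rho\to0}\frac{\sup\{d(f(p),f(x)):d(p,x)\le\rho\}}{\inf\{d(f(p),f(x)):d(p,x)\ge\rho\}}$$
is bounded. It is *1-quasiconformal* if in addition $H_f=1$ almost everywhere. It is *conformal* if it is a $C^\infty$ diffeomorphism whose differential maps horizontal spaces to horizontal spaces by similarities.

**Theorem.** *Let $M$ and $N$ be equiregular sub-Riemannian manifolds of Hausdorff dimension $Q\ge2$. Every 1-quasiconformal map $f:M\to N$ is conformal. In particular, every 1-quasiconformal map between sub-Riemannian contact manifolds is conformal.*

The second sentence follows from the first because a contact manifold of dimension $n$ is equiregular with $Q=n+1$. The condition $Q\ge2$ excludes only one-dimensional manifolds, where the statement is false.

### Previous results

The Euclidean case is due to Gehring [Ge] and Reshetnyak [Re]. The Riemannian case is due to Ferrand [Fe], with a later proof by Liimatainen and Salo [LS]. Capogna [Ca] treated Heisenberg groups, and Capogna and Cowling [CC] treated all Carnot groups.

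Capogna, Citti, Le Donne and Ottazzi [CCLO] proved the contact case. They also proved the equiregular case assuming a $C^{1,\alpha}$ and $W^{2,2}$ theory for the $Q$-Laplacian, and conjectured that the conclusion always holds. They verified their assumption on contact manifolds by extending Zhong's estimates [Zh]. Citti and Mukherjee [CM] later proved $C^{1,\alpha}$ estimates for $p$-Laplace type equations for all Hörmander systems of step two.

Austin and Tyson [AT] gave a proof by linear methods for maps of Heisenberg groups that are already $C^2$.

### What is new

The proof has three steps.

1. A comparison of ring capacities bounds the conformal factor above and below (§3).
2. The coordinates of $f$ then solve nondegenerate equations. One energy inequality in doubled variables gives them a derivative in every direction (§4). No commutators have to be estimated in that inequality.
3. Transported to $N$, these derivatives solve a system whose principal part is linear with smooth coefficients (§5).

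This replaces the gradient estimates for the degenerate equation, which are the long part of [CCLO]. It also removes the Riemannian approximation, the De Giorgi classes, the $Q$-harmonic coordinates, the Schauder theory, and the propagation of regularity from horizontal to vertical components. We use no result of [CCLO] and no earlier case of the Theorem. To my knowledge, the unconditional equiregular statement is new. We make no claim about general $Q$-harmonic functions.

Several ideas are borrowed. Bounding the conformal factor by capacities goes back to [Ge, Fe, Pa]. Our version uses Widman's hole-filling trick and Friedrichs' commutator computation. Equation (4.1) is the usual conformal invariance of the $Q$-Laplacian, as in [CCLO]. Doubling of variables is a classical device, and gaining fractional derivatives step by step comes from [Hö, Ca]. Lemma 7 is a Moser iteration. Sarvas [Sa], Liu [Li] and [AT] used the fact that vector fields transported by a conformal map satisfy linear equations.

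## 2. Standard facts

Everything below is local. Let $n\ge2$ be the topological dimension. Let $X=(X_1,\dots,X_r)$ and $Y$ be orthonormal horizontal frames on $M$ and $N$. We write $Xu=(X_iu)_{i\le r}$ and $X^*G=\sum_iX_i^*G_i$, where $X_i^*$ is the formal adjoint.

The space $S^{k,p}_{\rm loc}$ consists of the functions whose horizontal derivatives of order at most $k$ lie in $L^p_{\rm loc}$. The Euclidean $L^2$ Sobolev spaces are denoted $H^\sigma$. By Friedrichs' lemma, ordinary mollifications converge in $S^{1,p}_{\rm loc}$ for $p<\infty$. This justifies the product rules, chain rules and Sobolev test functions used below.

We use the *Popp measure* $\mathrm{vol}$ [Mo]. Iterated brackets map $H_p^{\otimes j}$ onto $H_p^{(j)}/H_p^{(j-1)}$ and induce an inner product there, depending smoothly on $p$. These inner products define the smooth measure $\mathrm{vol}$, and a Haar measure on the tangent Carnot group $G_p$. A graded isomorphism $G_p\to G_q$ that is isometric on the first layer preserves all the inner products, hence also this Haar measure.

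**(F1) Tangent groups and the ball-box theorem** [Be, Jea]. Complete $X$ to a frame $X_1,\dots,X_n$ adapted to the flag $H^{(j)}$, where $X_j$ is a bracket of length $\nu_j\le s$. Then $Q=\sum\nu_j$. Put
$$\delta_\varepsilon z=(\varepsilon^{\nu_j}z_j)_j,\qquad \Theta_p(z)=\exp\Big(\sum z_jX_j\Big)(p).$$
The fields $X_j^\varepsilon=\varepsilon^{\nu_j}(\Theta_p\delta_\varepsilon)^*X_j$ are smooth in $(p,\varepsilon,z)$ up to $\varepsilon=0$. At $\varepsilon=0$ they form the left-invariant frame of $G_p$ in exponential coordinates. The distances $d^\varepsilon(z,z')=\varepsilon^{-1}d(\Theta_p\delta_\varepsilon z,\Theta_p\delta_\varepsilon z')$ converge locally uniformly to the distance of $G_p$. For bounded $z,z'$, small $\varepsilon$, and $p$ in a compact set,
$$C^{-1}|z-z'|\le d^\varepsilon(z,z')\le C|z-z'|^{1/s}.\tag{2.1}$$
Small balls of radius $\rho$ are uniformly comparable to the boxes $\Theta_p\delta_\rho((-1,1)^n)$ and have volume comparable to $\rho^Q$.

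**(F2) Poincaré and Sobolev inequalities** [Jer, HaK]. For small balls $B$ of radius $\rho$ centred in a compact set,
$$\int_B|u-u_B|^Q\le C\rho^Q\int_{CB}|Xu|^Q.$$
Also $S^{1,p}_{\rm loc}\subset L^{\kappa p}_{\rm loc}$ for $1\le p<\infty$, where $\kappa=Q/(Q-1)$.

**(F3) Quasiconformal maps** [HeK, HKST, MM]. If $f$ is quasiconformal, then $g=f^{-1}$ is locally quasiconformal. Both maps preserve null sets and pull smooth functions back to $S^{1,Q}_{\rm loc}$. For almost every $p$, the maps $(\Theta_{f(p)}\delta_\varepsilon)^{-1}\circ f\circ\Theta_p\delta_\varepsilon$ converge locally uniformly to a graded isomorphism $Df(p):G_p\to G_{f(p)}$.

**(F4) Hörmander's estimate** [Hö]. There is $\theta>0$ such that, for $\sigma\ge0$, if $u,Xu\in H^\sigma_{\rm loc}$ then $u\in H^{\sigma+\theta}_{\rm loc}$.

(The case $\sigma>0$ follows from the case $\sigma=0$ applied to $\Lambda u$, with $\Lambda$ a properly supported elliptic pseudodifferential operator of order $\sigma$, since $[X_i,\Lambda]$ has order $\sigma$.)

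**(F5) Linear $L^p$ regularity** [RS]. Let $\mathcal L=Y^*aY$, where $a$ is a smooth, symmetric, positive definite matrix. Let $k\ge0$ and $1<p<\infty$. If $w\in S^{k+1,p}_{\rm loc}$ and $\mathcal Lw\in S^{k,p}_{\rm loc}$, then $w\in S^{k+2,p}_{\rm loc}$.

(Up to horizontal first-order terms, $-\mathcal L$ is the sum of the squares of the fields $a^{1/2}Y$.)

**(F6) Fractional seminorms** [BBM]. For a Euclidean ball $U$ and $0<\sigma<1$, a function $u\in L^2(U)$ lies in $H^\sigma(U)$ exactly when
$$[u]_{\sigma,U}^2=\iint_{U\times U}\frac{|u(x)-u(x')|^2}{|x-x'|^{n+2\sigma}}\,dx\,dx'<\infty .$$
It lies in $H^1(U)$ exactly when $(1-\sigma)[u]^2_{\sigma,U}$ stays bounded as $\sigma\uparrow1$.

From now on $f$ is 1-quasiconformal and $g=f^{-1}$.

**Lemma 1.** *For almost every $p$ we have $Df(p)=\delta_{\lambda(p)}L_p$, where $\lambda(p)>0$ and $L_p$ is isometric on the first layer, and $Dg(f(p))=Df(p)^{-1}$. There is a measurable orthogonal matrix $O$ such that*
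$$f^*\mathrm{vol}_N=\lambda^Q\,\mathrm{vol}_M,\qquad X(v\circ f)=\lambda\,O\,(Yv)\circ f\tag{2.2}$$
*whenever $v$ or $v\circ f$ is smooth.*

*Proof.* Suppose $Df(p)$ exists and $H_f(p)=1$. If $d(0,z)<1<d(0,z')$ in $G_p$, then (F1) and the definition of $H_f$ give $d(0,Df(p)z)\le d(0,Df(p)z')$. Let $z,z'$ tend to arbitrary horizontal unit vectors. It follows that $Df(p)$ stretches all such vectors by the same factor $\lambda(p)$.

The rescalings of $f$ and $g$ are mutually inverse, so their limits are too.

Let $J_f$ be the density of $f^*\mathrm{vol}_N$. The map $Df(p)$ multiplies Popp measure by $\lambda(p)^Q$. Lebesgue differentiation and the uniform convergence in (F3) therefore give $J_f\le\lambda^Q$ almost everywhere. Likewise $J_g\circ f\le\lambda^{-Q}$. Since $J_f\cdot(J_g\circ f)=1$, equality holds.

Finally, the weak derivative $X_i$ of a continuous Sobolev function agrees almost everywhere with its derivative along the flow line $t\mapsto\Theta_p(te_i)$. Hence $X_i(v\circ f)=dv(Df\,X_i)$ for smooth $v$. This is (2.2), with $L_pX_i=\sum_jO_{ij}(p)Y_j$. The same argument for $g$ covers the case of smooth $v\circ f$. ∎

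The rest of the proof uses only (F3) and Lemma 1 about the map. These are symmetric in $f$ and $g$.

## 3. The conformal factor is bounded

**Proposition 2.** *Both $\lambda$ and $1/\lambda$ belong to $L^\infty_{\rm loc}$.*

By symmetry it suffices to bound $\lambda$ from below. We show that corresponding rings around $p$ and $f(p)$ have the same conformal modulus up to a bounded error. A very small $\lambda(p)$ would contradict this.

Fix a point $p$ as in Lemma 1, lying in a given small compact set. **All constants in this section, including $k_0$ and $k_1$, are independent of $p$.**

Use the chart $\Theta_p$ on $M$ and the chart $\Theta_{f(p)}\circ L_p$ on $N$, and replace $Y$ by the frame $O(p)Y$. The linear maps $L_p^{\pm1}$ commute with dilations. They are uniformly bounded because they preserve the Popp inner products. So the estimates of (F1) and (F2) hold uniformly in both charts.

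In these charts the horizontal frames satisfy $X^0=Y^0$. Normalize Lebesgue measure $dz$ to be the Popp measure of $G_p$. Then both volumes have the form $(1+O(|z|))\,dz$, and on bounded sets
$$|X^\varepsilon-Y^\varepsilon|\le C\varepsilon,\qquad \delta_\varepsilon^{-1}\circ f\circ\delta_\varepsilon\to\delta_{\lambda(p)}\ \text{ uniformly}.\tag{3.1}$$

Define boxes and annuli by
$$B_k=\delta_{2^{-k}}\big((-1,1)^n\big),\qquad A_k=B_k\setminus\overline{B_{k+2}},\qquad A_k^*=B_{k-1}\setminus B_{k+3}.$$
Fix $\eta\in C_c^\infty(B_0)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$, and put $\eta_k=\eta\circ\delta_{2^k}$. For smooth $u$, let $c_k$ be the $dz$-mean of $u$ on $A_k$, and let
$$e_k=e_k(u)=\int_{A_k^*}|Xu|^Q\,d\mathrm{vol}_M .$$
The $Q$-energy is scale invariant: if $\varepsilon=2^{-k}$ and $\hat u=u\circ\delta_\varepsilon$, then $\int_{A_0^*}|X^\varepsilon\hat u|^Q\,dz$ is comparable to $e_k$. Fix a sufficiently large integer $k_0$.

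**Lemma 3.** *Let $k\ge k_0-2$, let $\varepsilon$ and $\hat u$ be as above, and put $\omega(z)=\varepsilon^{-n}\int_{|z'-z|<\varepsilon}|\hat u(z')-\hat u(z)|\,dz'$. Then*
$$\|\hat u-c_k\|_{L^Q(A_0)}\le Ce_k^{1/Q},\qquad \|\omega\|_{L^Q(A_0)}\le C2^{-k/s}e_k^{1/Q}.$$

*Proof.* For small $t>0$, take a maximal $t^{1/s}$-separated subset of $(A_0,d^\varepsilon)$. Consider the $d^\varepsilon$-balls $B$ of radius $Ct^{1/s}$ around its points. By (2.1), every pair $z,z'$ with $z\in A_0$ and $|z-z'|<t$ lies in one of them. By (F1), the enlarged balls $CB$ lie in $A_0^*$ and have bounded overlap. Thus (F2) gives
$$t^{-n}\int_{A_0}\int_{|z'-z|<t}|\hat u(z')-\hat u(z)|^Q\,dz'dz\le C\sum_B\int_B|\hat u-\hat u_B|^Q\le Ct^{Q/s}e_k .$$
Taking $t=\varepsilon$ and using Hölder's inequality gives the second estimate.

For the first, fix a small $t$ and cover $A_0$ by finitely many open subsets of diameter less than $t$. On each subset, $\hat u$ is within $Ce_k^{1/Q}$ of a constant in $L^Q$. The constants for overlapping subsets differ by at most $Ce_k^{1/Q}$. Since $n\ge2$, the set $A_0$ is connected, and the estimate follows. ∎

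For $m>k_0$, let $\mathcal C_m$ be the set of $u\in C_c^\infty(B_{k_0})$ that are constant on $B_m$. Put
$$\mathcal J_M(u)=u(0)-\int|Xu|^Q\,d\mathrm{vol}_M,\qquad I_M(m)=\sup_{\mathcal C_m}\mathcal J_M .$$
Define $\mathcal J_N$ and $I_N$ in the same way. Up to a constant factor, $I_M(m)$ is the conformal modulus $\mathrm{cap}_Q^{1/(1-Q)}$ of the ring $B_{k_0}\setminus B_m$. By uniform continuity, we can fix $k_1>k_0$ with $g(B_{k_1})\subset B_{k_0}$.

**Lemma 4.** *The numbers $I_M(m)$ are finite, and the following hold with constants $c,C>0$ independent of $m$.*

(a) *$I_M(m+l)\ge I_M(m)+cl$ for all integers $l\ge0$.*

(b) *There is $u\in\mathcal C_m$, supported in $B_{k_1}$, with $\mathcal J_M(u)\ge I_M(m)-C$ and $e_k(u)\le Ck$ for all $k\ge k_0$.*

*The same statements hold on $N$.*

*Proof.* (a) Add $t\sum_{j=m}^{m+l-1}\eta_j$ to any $u\in\mathcal C_m$. The result lies in $\mathcal C_{m+l}$. The gradients of $u$ and of the $\eta_j$ are nonzero on disjoint sets, so $\mathcal J_M$ increases by at least $l(t-Ct^Q)$. Choose $t>0$ small.

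(b) Let $u\in\mathcal C_m$, and let $E_k$ be its $Q$-energy outside $B_k$, so that $e_k=E_{k+3}-E_{k-1}$. We have $c_{k_0-2}=0$, and consecutive annuli $A_j$ overlap. Hence Lemma 3 and Young's inequality give
$$|c_k|\le C\sum_{j=k_0-2}^ke_j^{1/Q}\le Ck+\tfrac12E_{k+3}.\tag{3.2}$$
Since $u(0)=c_m$, this shows that $I_M(m)<\infty$.

Now choose $u$ with $\mathcal J_M(u)\ge I_M(m)-1$. For $k\ge k_0$, the function $u_k=\eta_k(u-c_k)$ lies in $\mathcal C_m$; it vanishes identically if $k\ge m$. Its gradient equals that of $u$ on $B_{k+1}$. Its energy elsewhere is at most $Ce_k$, by Lemma 3. Therefore
$$1\ge\mathcal J_M(u_k)-\mathcal J_M(u)\ge E_{k-1}-|c_k|-Ce_k .\tag{3.3}$$
Combined with (3.2), this gives
$$E_{k-1}\le Ck+\tfrac12E_{k+3}+C(E_{k+3}-E_{k-1}).$$
So $E_{k-1}\le\gamma E_{k+3}+Ck$ with $\gamma=(C+\frac12)/(C+1)<1$. The sequence $E_k$ is bounded, so iteration yields
$$E_{k-1}\le C\sum_{j\ge0}\gamma^j(k+4j)\le Ck .$$
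Thus $e_k+|c_k|\le Ck$. By (3.3), the function $u_{k_1}$ has the required properties. ∎

**Lemma 5.** *$I_N(m+2)\ge I_M(m)-C$, with $C$ independent of $m$.*

*Proof.* Take $u$ from Lemma 4(b). We mollify it on each annulus to obtain a competitor on $N$.

Let $\phi_\varepsilon$ be a standard even, nonnegative mollifier supported in $\{|z|<\varepsilon\}$. Define a convolution operator $P_k$ by
$$(P_kh)\circ\delta_\varepsilon=\phi_\varepsilon*(h\circ\delta_\varepsilon),\qquad\varepsilon=2^{-k}.$$
The functions $\chi_k=\eta_k-\eta_{k+1}$, for $k\ge k_0$, are nonnegative and vanish outside $A_k$. Their sum is at most $1$, and equals $1$ on $B_{k_1}\setminus\{0\}$. Put
$$v=\sum_{k\ge k_0}\chi_kP_ku\quad\text{away from }0,\qquad v(0)=u(0).$$
On $A_k$, the function $P_ku$ depends only on $u|_{A_k^*}$. Hence $v=u(0)$ on $B_{m+2}$, and $v\in\mathcal C_{m+2}$. Since $u\sum_kY\chi_k=0$, we have $Yv=V+\sum_kR_k$, where
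$$V=\sum_k\chi_kP_k(Xu),\qquad R_k=\chi_k\big(YP_ku-P_kXu\big)+(Y\chi_k)(P_ku-u).$$

To estimate $R_k$, rescale by $\delta_\varepsilon$. Integration by parts gives
$$\big(Y_i^\varepsilon(\phi_\varepsilon*\hat u)-\phi_\varepsilon*X_i^\varepsilon\hat u\big)(z)=\int\Gamma_i(z,z')\,\big(\hat u(z')-\hat u(z)\big)\,dz',$$
where
$$\Gamma_i(z,z')=\big(Y_i^\varepsilon(z)-X_i^\varepsilon(z')\big)\cdot\nabla\phi_\varepsilon(z-z')+\phi_\varepsilon(z-z')\operatorname{div}X_i^\varepsilon(z').$$
Subtracting $\hat u(z)$ is allowed because the left side vanishes on constants. By (3.1), $|\Gamma_i|\le C\varepsilon^{-n}$, so the integral is at most $C\omega(z)$ in absolute value. Also $|\phi_\varepsilon*\hat u-\hat u|\le C\omega$. Lemma 3 and the bound $e_k\le Ck$ now give
$$\|R_k\|_{L^Q}\le C2^{-k/s}k^{1/Q},\qquad\|V\|_{L^Q(A_k)}\le Ck^{1/Q}.$$
Apply $|a+b|^Q\le|a|^Q+Q|b|(|a|+|b|)^{Q-1}$ and Hölder's inequality on each $A_k$, where the volume densities are $1+O(2^{-k})$. We obtain
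$$\int|Yv|^Q\,d\mathrm{vol}_N\le\int|V|^Q\,dz+C\sum_kk\,2^{-k/s}.$$

Finally, $|P_k\chi_k-\chi_k|\le C2^{-k}\mathbf 1_{A_k^*}$. By Jensen's inequality and the symmetry of $P_k$,
$$\int|V|^Q\,dz\le\sum_k\int(P_k\chi_k)\,|Xu|^Q\,dz\le\int|Xu|^Q\,d\mathrm{vol}_M+C\sum_kk\,2^{-k}.$$
Both series converge, so $\mathcal J_N(v)\ge\mathcal J_M(u)-C$. ∎

*Proof of Proposition 2.* Suppose $\lambda(p)<2^{-l}$ for an integer $l\ge3$. By (3.1), $f(B_{m-l})\subset B_m$ for large $m$. Take $v\in\mathcal C_m$ from Lemma 4(b) on $N$.

The function $v\circ f$ has compact support in $B_{k_0}$ and is constant on $B_{m-l}$. By (2.2), it has the same $Q$-energy as $v$. Its fine mollifications lie in $\mathcal C_{m-l+1}$, so $I_M(m-l+1)\ge I_N(m)-C$. Lemmas 5 and 4(a) then give
$$I_M(m-l+1)\ge I_M(m-2)-C\ge I_M(m-l+1)+c(l-3)-C .$$
Hence $l$ is bounded independently of $p$. ∎

## 4. One derivative in every direction

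Fix any point of $M$. Choose coordinates $x$ near it and $y$ near its image in which the Popp measures are Lebesgue measure. (Replace one coordinate by a primitive of the density.) After a linear change of determinant one, we may assume $Yy^j\neq0$ near the image point for every $j=1,\dots,n$.

Work on a small coordinate ball $\Omega$ around the point, and write $f^j=y^j\circ f$. By (2.2) and Proposition 2,
$$C^{-1}\le\lambda\le C,\qquad C^{-1}\le|Xf^j|\le C\qquad\text{a.e. on }\Omega .$$
By approximation, composition with $f$ identifies $S^{1,2}_{\rm loc}(f(\Omega))$ with $S^{1,2}_{\rm loc}(\Omega)$, and (2.2) holds for such functions.

Let $\Phi(\xi)=|\xi|^{Q-2}\xi$. Fix $j$, and put $v=y^j$ and $u=f^j$. For $\varphi\in C_c^\infty(\Omega)$, (2.2) gives
$$\int\Phi(Xu)\cdot X\varphi\,dx=\int\Phi(Yv)\cdot Y(\varphi\circ g)\,dy=\int\lambda^Q\,\big(Y^*\Phi(Yv)\big)\circ f\;\varphi\,dx .$$
Since $|Xu|=\lambda\,|Yv|\circ f$, this says
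$$X^*\Phi(Xu)=b(f)\,|Xu|^Q,\tag{4.1}$$
where $b=|Yv|^{-Q}\,Y^*\Phi(Yv)$ is smooth.

On the shell $C^{-1}\le|\xi|\le C$, the map $\Phi$ is smooth and Lipschitz. There it also satisfies $(\Phi(\xi)-\Phi(\xi'))\cdot(\xi-\xi')\ge c|\xi-\xi'|^2$.

**Proposition 6.** *Both $f$ and $Xf$ belong to $H^1_{\rm loc}(\Omega)$.*

*Proof.* For a function $h$ on $\Omega$, write $\Delta h(x,x')=h(x)-h(x')$. On $\Omega\times\Omega$, let $Z_i$ be the sum of $X_i$ acting in $x$ and $X_i$ acting in $x'$. Then, in the sense of distributions,
$$Z_i\,\Delta h=\Delta(X_ih).$$
Write (4.1) as $\sum_iX_i\Phi_i(Xu)=F$, where $F=-b(f)|Xu|^Q-\sum_i(\operatorname{div}X_i)\Phi_i(Xu)$. It follows that
$$\sum_iZ_i\,\Delta\Phi_i(Xu)=\Delta F,\qquad|\Delta F|\le C\big(|x-x'|+|\Delta f|+|\Delta Xu|\big).\tag{4.2}$$

For $0<\sigma<1$ and $\tau>0$, let
$$K(x,x')=(|x-x'|^2+\tau)^{-(n+2\sigma)/2}.$$
Since $|X_i(x)-X_i(x')|\le C|x-x'|$, we have $|Z_iK|\le CK$, uniformly in $\sigma$ and $\tau$.

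Take Euclidean balls $U'\Subset U\Subset\Omega$ and $\zeta\in C_c^\infty(U\times U)$ with $0\le\zeta\le1$ and $\zeta=1$ on $U'\times U'$. Testing (4.2) with $\zeta^2K\Delta u$ gives
$$\iint\zeta^2K\,\Delta\Phi(Xu)\cdot\Delta Xu=\sum_i\iint\Delta\Phi_i(Xu)\,\Delta u\;Z_i^*(\zeta^2K)-\iint\zeta^2K\,\Delta F\,\Delta u .$$
All the integrands are bounded, and $|Z_i^*(\zeta^2K)|\le C\zeta K$. Hence
$$\iint\zeta^2K|\Delta Xu|^2\le C\iint\zeta K\,|\Delta u|\,\big(|\Delta Xu|+|\Delta f|+|x-x'|\big).$$
Absorb the first term by Young's inequality, sum over $j$, and let $\tau\to0$. The result is
$$[Xf]^2_{\sigma,U'}\le C\,[f]^2_{\sigma,U}+\frac C{1-\sigma},\tag{4.3}$$
with $C$ independent of $\sigma$.

So for $0\le\sigma<1$, $f\in H^\sigma_{\rm loc}$ implies $Xf\in H^\sigma_{\rm loc}$; for $\sigma=0$ this is already known. By (F4) it then implies $f\in H^{\sigma+\theta}_{\rm loc}$. After finitely many steps, $f\in H^1_{\rm loc}$. Now multiply (4.3) by $1-\sigma$ and let $\sigma\uparrow1$. By (F6), $Xf\in H^1_{\rm loc}$. ∎

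## 5. Smoothness

Let $\partial f=(\partial_kf^j)$ be the Euclidean Jacobian matrix. Keep $u=f^j$ and put $w=(w_k)=(\partial_ku)$. Since $X_iw_k=\partial_kX_iu-[\partial_k,X_i]u$, Proposition 6 gives $\partial f\in S^{1,2}_{\rm loc}$.

The derivative of $\Phi$ is
$$a(\xi)=|\xi|^{Q-2}\,\mathrm{Id}+(Q-2)|\xi|^{Q-4}\,\xi\otimes\xi,$$
which is symmetric and uniformly positive definite on the shell. Applying $\partial_k$ to (4.1) gives
$$X^*\big(a(Xu)Xw_k\big)=X^*G_k+h_k,\tag{5.1}$$
where
$$G_k=-a(Xu)\,[\partial_k,X]u,\qquad h_k=\partial_k\big(b(f)|Xu|^Q\big)-\sum_i[\partial_k,X_i^*]\,\Phi_i(Xu).$$
The commutators are first-order operators with smooth coefficients. Therefore
$$|G_k|\le C|w|,\qquad|h_k|\le C(1+|\partial f|+|Xw|).$$

**Lemma 7.** *$\partial f\in L^p_{\rm loc}$ for every $p<\infty$.*

*Proof.* Suppose $\partial f\in L^{2+2\beta}_{\rm loc}$ for some $\beta\ge0$. This is true for $\beta=0$. Let $0\le\zeta\le1$ be a smooth cutoff in $\Omega$, and let $\psi=\min(t,1+|w|^2)^\beta$ with $t>1$. Then
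$$|w||X\psi|\le2\beta\psi|Xw|,\qquad\sum_kw_k\,a(Xu)Xw_k\cdot X\psi=\tfrac12\,a(Xu)X|w|^2\cdot X\psi\ge0 .$$
In particular $\zeta^2\psi w_k\in S^{1,2}$. Test (5.1) with this function and sum over $k$:
$$\int\zeta^2\psi|Xw|^2\le C\int\zeta\psi\,(1+|\partial f|)\,(1+|\partial f|+|Xw|).$$
Here $C$ depends on $\beta$ and $\zeta$ but not on $t$. Absorbing the last term and letting $t\to\infty$ gives
$$\int\zeta^2(1+|w|^2)^\beta|Xw|^2\le C\int_{\operatorname{supp}\zeta}(1+|\partial f|)^{2+2\beta}.$$
Thus $(1+|w|^2)^{(1+\beta)/2}\in S^{1,2}_{\rm loc}\subset L^{2\kappa}_{\rm loc}$. This holds for every $j$, so $\partial f\in L^{\kappa(2+2\beta)}_{\rm loc}$. Iterate. ∎

*Proof of the Theorem.* We move (5.1) to $N$, where its principal coefficients become smooth. Put
$$W=(\partial f)\circ g,\qquad\mathcal L_j=Y^*\,a(Yy^j)\,Y .$$
Then $W$ lies in $S^{1,2}_{\rm loc}$ and in $L^p_{\rm loc}$ for all $p<\infty$. The operator $\mathcal L_j$ satisfies the hypotheses of (F5). Since $a(\lambda O\xi)=\lambda^{Q-2}O\,a(\xi)\,O^T$, (2.2) gives, for $\varphi\in C_c^\infty(f(\Omega))$,
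$$\int a(Yy^j)\,YW_k^j\cdot Y\varphi\,dy=\int a(Xu)\,Xw_k\cdot X(\varphi\circ f)\,dx .$$
By the product rule, $X^*G_k+h_k$ is a locally integrable function. Hence
$$\mathcal L_jW_k^j=\big(\lambda^{-Q}(X^*G_k+h_k)\big)\circ g .$$

We need only the general form of this right side. Call a smooth function $T(x,y,W)$ *tame* if it and each of its derivatives grow at most polynomially in $W$, uniformly for bounded $x,y$. We make three observations.

- The matrix $Xf$ is linear in $\partial f$ with smooth coefficients, and $Xu$ takes values in a compact shell. So any function of $Xu$ that is smooth near the shell equals a tame function of $(x,f,\partial f)$.
- Each $\partial_lX_iu$ is a smooth linear combination of entries of $\partial f$ and $X\partial f$. Hence $X^*G_k+h_k$ is affine in $X\partial f$, with tame coefficients.
- The entries of $\lambda O$ are the components of the vectors $X_if$ in the frame $Y$ at $f(x)$, so they are tame. This matrix stays in a compact set of invertible matrices, so $(\lambda O)^{-1}$ and $\lambda^{-Q}$ are tame too.

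Using (2.2) to convert $X$-derivatives into $Y$-derivatives, we obtain
$$\mathcal L_jW_k^j=T_0(g,y,W)+T_1(g,y,W)\cdot YW,\qquad Yg=T_2(g,y,W),\tag{5.2}$$
with tame $T_0,T_1,T_2$, the first two depending on $j$ and $k$.

Suppose $YW\in L^p_{\rm loc}$ for some $p\ge2$, as is true for $p=2$. Then the right side of the first equation lies in $L^q_{\rm loc}$ for all $1<q<p$. By (F5), $W\in S^{2,q}_{\rm loc}$, and by (F2), $YW\in L^{\kappa q}_{\rm loc}$. Iterating, we find that $W$ and $g$ belong to $\mathcal S^1$, where
$$\mathcal S^m=\bigcap_{1<p<\infty}S^{m,p}_{\rm loc}.$$

Now suppose $W,g\in\mathcal S^m$ with $m\ge1$. By the chain rule and Hölder's inequality, each $T_i(g,y,W)$ lies in $\mathcal S^m$. Then (5.2) gives $\mathcal L_jW_k^j\in\mathcal S^{m-1}$ and $Yg\in\mathcal S^m$. By (F5), $W,g\in\mathcal S^{m+1}$.

So $g\in\mathcal S^m$ for every $m$. Since the fields $Y_i$ are bracket generating, $g$ lies in every local Euclidean Sobolev space and is smooth. By symmetry $f$ is smooth as well, so it is a diffeomorphism. By (2.2), its differential maps horizontal spaces to horizontal spaces by similarities almost everywhere. By continuity, it does so everywhere. ∎
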